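\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\poly}{poly}
\newcommand{\mA}{\mathbf{A}}\newcommand{\mB}{\mathbf{B}}
\newcommand{\mC}{\mathbf{C}}\newcommand{\mI}{\mathbf{I}}
\newcommand{\mK}{\mathbf{K}}\newcommand{\mL}{\mathbf{L}}
\newcommand{\mM}{\mathbf{M}}\newcommand{\mN}{\mathbf{N}}
\newcommand{\mQ}{\mathbf{Q}}\newcommand{\mU}{\mathbf{U}}
\newcommand{\mV}{\mathbf{V}}\newcommand{\mX}{\mathbf{X}}
\newcommand{\mY}{\mathbf{Y}}\newcommand{\mZ}{\mathbf{Z}}
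\newcommand{\Relax}{\textsc{Relax}}

\title{Faster Dynamic Distances via Implicit Dijkstra Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exact distance queries in an unweighted directed graph that changes by edge insertions and deletions. The fastest known data structure, due to van den Brand, Karczmarz and Patel, has update and query time $O(n^{1.58})$. This drops to $O(n^{1.536})$ with the rectangular matrix multiplication bounds proved in October 2026. We obtain $O(n^{1.506})$ worst-case update and query time, and we improve the update time along their whole update--query tradeoff.

Our main tool is a version of Dijkstra's algorithm whose edge weights are given only implicitly, as the lowest degrees occurring in a polynomial matrix plus a low-rank correction. It reads polylogarithmically many coefficients from each entry of the matrix and never expands the correction. Earlier algorithms based on hitting sets paid a factor equal to the degree for every pair of vertices in the hitting set, and our search removes this factor.

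The same tool gives fully dynamic exact \emph{single-source} distances in $O(n^{1.75+\epsilon})$ worst-case time, where the previous bound was $O(n^{1.933})$. It also gives a faster distance oracle for batches of edge failures.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be an unweighted directed graph on $n$ vertices whose edges are inserted and deleted one at a time. Between updates, we are asked for the distance from a vertex $s$ to a vertex $t$. Breadth-first search answers in $O(n^2)$ time without any data structure, so the goal is to make both operations subquadratic in the worst case. Assuming the combinatorial Boolean matrix multiplication conjecture, this requires fast matrix multiplication \cite{AW14}. We write $\MM(a,b,c)$ for the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix, and $\tO(\cdot)$ suppresses polylogarithmic factors.

\paragraph{Truncated Inverses and Hitting Sets}
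The first subquadratic solution is due to Sankowski \cite{San05}. It maintains $(\mI-x\mA)^{-1}$ modulo $x^{h+1}$, where $\mA$ is the adjacency matrix. The entries of this inverse reveal all distances up to $h$. For longer distances one samples a set $H$ of roughly $m=n/h$ vertices, which cuts shortest paths into pieces of at most $h$ edges \cite{UY91}, and runs Dijkstra's algorithm on $H$.

The search itself takes about $m^2$ time. Its edge weights, however, come from $m^2$ polynomials with $h$ coefficients each, and one update can change all of them. The resulting cost $m^2h=nm$ is paid in \cite{San05,BNS19,BFN22,KS23}. Van den Brand and Karczmarz \cite{BK23} identify this factor $h$ per pair as the reason why the approach does not give single-source distances in subquadratic time.

\paragraph{Dynamic Frobenius Form}
Karczmarz and Sankowski \cite{KS23} brought the Frobenius form of $\mA$ into dynamic distance oracles. Recently, van den Brand, Karczmarz and Patel \cite{BKP26} showed how to maintain this form in subquadratic time, which makes hitting sets unnecessary. For a parameter $k$, their data structure spends $\tO(nk)$ time per operation and performs a reset of cost $\tO(\MM(n,k,k)\,n/k)$ once every $k$ updates. This is the best known tradeoff.

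\paragraph{Searching an Implicit Matrix}
We return to hitting sets and show that the factor $h$ per pair is avoidable. The submatrix on $H$ is kept as an old copy plus a correction of rank $O(k)$, and we run Dijkstra's algorithm directly on this representation in $\tO(m^2+nk)$ time. A hitting set of size about $\sqrt{nk}$ now fits in the $\tO(nk)$ budget, where previously only size $k$ did. A larger hitting set means shorter polynomials, and then a reset consists of fewer and larger matrix products, on which fast matrix multiplication saves more.

\subsection{Our Results}\label{sec:results}

Our data structures are Monte Carlo. Over any sequence of $\poly(n)$ operations, all answers are correct with high probability, even if the operations depend on earlier answers. All time bounds are worst-case. Numerical exponents use the current bounds on rectangular matrix multiplication \cite{Ope26,Uzn26,ABZ26}, stated as Theorem~\ref{thm:rect}, and $\epsilon>0$ is an arbitrarily small constant.

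\paragraph{Dynamic Distances}
The main result is the following tradeoff.

\begin{theorem}\label{thm:main}
For any integers $1\le k\le m\le n$, there is a data structure that maintains an unweighted directed graph on $n$ vertices under edge insertions and deletions and answers exact $st$-distance queries for arbitrary $s,t$, with
\[
\text{update time }\ \tO\Big(nk+\MM(n,m,k)\cdot\frac{n}{mk}\Big)
\qquad\text{and query time }\ \tO(nk+m^2).
\]
It takes $\tO(n^\omega)$ time to initialize and stores $\tO(n^2)$ words. For suitable $k$ and $m$, both the update time and the query time are $O(n^{1.506})$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c}
Reference & Update & Query\\ \hline
\cite{San05} & $n^{1.896}$ & $n^{1.528}$\\
\cite{BNS19} & $n^{1.764}$ & $n^{1.764}$\\
\cite{KS23} & $n^{1.673}$ & $n^{1.673}$\\
\cite{BKP26} & $n^{1.58}$ & $n^{1.58}$\\ \hline
\cite{BKP26} with Theorem~\ref{thm:rect} & $n^{1.536}$ & $n^{1.536}$\\
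\textbf{Theorem~\ref{thm:main}} & $\mathbf{n^{1.506}}$ & $\mathbf{n^{1.506}}$\\ \hline
\cite{BKP26} with Theorem~\ref{thm:rect} & $n^{1.563}$ & $n^{1.5}$\\
\textbf{Theorem~\ref{thm:main}} & $\mathbf{n^{1.511}}$ & $\mathbf{n^{1.5}}$
\end{tabular}
\caption{Fully dynamic exact distances. The first four rows are as listed in \cite{BKP26} and use older matrix multiplication bounds. The other rows all use the current ones.}
\label{tab:bounds}
\end{table}

The case $m=k$ gives the time bounds of \cite[Theorem~1.1]{BKP26}. Raising $m$ to $\sqrt{nk}$ keeps the query time at $\tO(nk)$ and never increases the update bound. With current exponents, the update time is polynomially smaller for every query time $n^{1+\kappa}$ with $\kappa>0$; see Table~\ref{tab:bounds}. For $\kappa\le\sqrt2-1$ it is $O(n^{2-\kappa+\epsilon})$, compared with $O(n^{2-\kappa+\kappa^2/4+\epsilon})$ for \cite{BKP26}. Our space bound is larger than their $O(n^2)$ by logarithmic factors.

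\paragraph{Single-Source Distances}
Our search finds the distances to all of its destinations at once. This gives a second dynamic result.

\begin{theorem}\label{thm:sssp}
There is a data structure that maintains an unweighted directed graph under edge insertions and deletions and, for any query vertex $s$, returns the exact distances from $s$ to all vertices. Updates and queries take $O(n^{7/4+\epsilon})$ time. Within the same query time it can report a shortest path from $s$ to any given vertex.
\end{theorem}

The previous randomized bound for single-source distances is $O(n^{1.933})$, and it would be $\tO(n^{2-1/14})$ even if $\omega=2$ \cite{BK23}.

\paragraph{Batches of Failures}
The sensitivity oracles of \cite{KS23} and \cite[Theorem~1.4]{BKP26} process $k$ edge failures in $\tO(nk^{\omega-1})$ time and then answer queries in $\tO(nk)$ time. We reduce the first bound.

\begin{theorem}\label{thm:sens}
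An unweighted directed graph can be preprocessed in $\tO(n^\omega)$ time into $\tO(n^2)$ words so that the following holds. Any batch of $k\le n$ edge deletions and insertions can be processed in $\tO(\MM(\sqrt{nk},k,k)\sqrt{n/k})$ time. Afterwards, $st$-distance queries in the modified graph take $\tO(nk)$ time.
\end{theorem}

For $k=n^\kappa$, the exponent of the batch time falls from $1+\kappa+\kappa/4$ to $1+\kappa+\kappa^2/(2+2\kappa)$. This is an improvement for every $0<\kappa<1$.

\paragraph{What Remains Open}
The natural target for Theorem~\ref{thm:main} is the exponent $3/2$, which \cite{BKP26} attains if $\omega=2$. We fall short of it by less than $0.006$. Our theorem would reach it if the rectangular exponent $\omega(1,\frac34,\frac12)$ were $7/4$, while the known bound is $169/96\approx1.7604$. No choice of parameters goes below $3/2$, since our update bound is at least $nk+n^2/k$. We do not know whether distances can be maintained as fast as reachability, for which $O(n^{1.31})$ is known \cite{BNS19,Uzn26}. Our method also does not improve the bounds of \cite{BKP26} for dynamic matrix powers or characteristic polynomials.

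\subsection{Further Related Work}

Approximate distances have been studied with algebraic tools in \cite{BN19,BHG21,BFN22}. A deterministic data structure for exact single-source distances, with $O(n^{1.969})$ time per operation, is given in \cite{BK23}. The OMv conjecture rules out $O(n^{1-\epsilon})$ update and query time already for reachability \cite{HKNS15}. Larger conditional lower bounds were derived from hinted versions of OMv \cite{BNS19}, although these versions have since been refuted for small hints \cite{AV26}.

\section{Preliminaries}

\paragraph{Fields and Polynomials}
Let $G=(V,E)$ have vertex set $V=\{1,\dots,n\}$ and no self-loops, and let $\delta(u,v)$ be the distance from $u$ to $v$. We compute over $\F=\Z_p$ for a sufficiently large prime $p=\poly(n)$, so a field operation takes constant time. For a degree bound $h$, let $\cR=\F[x]/\langle x^{h+1}\rangle$. We write $[x^\ell]f$ for the coefficient of $x^\ell$ in $f$, with $[x^\ell]f=0$ for $\ell<0$. Multiplication in $\cR$ and inversion of units take $\tO(h)$ time \cite{CK91}. The submatrix of $\mM$ with rows $S$ and columns $S'$ is $\mM_{S,S'}$, and $a[z]$ is entry $z$ of a vector $a$.

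\paragraph{Matrix Multiplication}
We use the standard properties of $\MM$: it is symmetric in its arguments, $\MM(a,b,c)\ge ab$, and $\MM(a,b,cd)\le d\cdot\MM(a,b,c)$. By evaluation and interpolation, matrices of polynomials of degree $O(h)$ can be multiplied in $\tO(h\cdot\MM(a,b,c))$ time. Let $\omega(a,b,c)$ be the exponent of $\MM(n^a,n^b,n^c)$, and let $\omega=\omega(1,1,1)$. The following extension of the bound $\omega\le9/4$ \cite{Ope26} is due to Uzna\'nski in characteristic zero and to Amanov, van den Berg and Zuiddam over all fields.

\begin{theorem}[{\cite[Theorem 1.1]{Uzn26}, \cite[Theorem 1.2]{ABZ26}}]\label{thm:rect}
Let $a\ge b\ge c>0$. If $c(a+b)\le ab$, then $\omega(a,b,c)=a+b$. Otherwise,
\[
\omega(a,b,c)\le\frac{a+b+c}{2}+\frac14\Big(\frac{ab}{c}+\frac{ac}{b}+\frac{bc}{a}\Big).
\]
\end{theorem}

Although our field depends on $n$, the theorem applies: a fixed bilinear algorithm over $\mathbb{Q}$ is valid modulo every sufficiently large prime.

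\paragraph{Frobenius Form}
A matrix $\mA\in\F^{n\times n}$ is \emph{generic} if $\mK=[v\,|\,\mA v\,|\cdots|\,\mA^{n-1}v]$ is invertible for some vector $v$, which is then called \emph{cyclic}. In that case $\mA=\mK\mC\mK^{-1}$, where $\mC e_i=e_{i+1}$ for $i<n$. We call the triple $\mK,\mC,\mK^{-1}$ a \emph{Frobenius form} of $\mA$. Given a cyclic vector, it can be computed in $\tO(n^\omega)$ time \cite{Kel85}. It can also be updated, as follows.

\begin{theorem}[{\cite[Theorem 1.3]{BKP26}}]\label{thm:frobupdate}
Suppose we are given a Frobenius form of $\mA$ and vectors $u_1,v_1,\dots,u_m,v_m\in\F^n$ such that $\mA+\sum_{i\le j}u_iv_i^\top$ is generic for all $j\le m$. Then a Frobenius form of $\mA+\sum_{i\le m}u_iv_i^\top$ can be computed, with high probability, in $\tO(\MM(n,m,m)\,n/m)$ time.
\end{theorem}

\paragraph{Encoding a Graph}
Choose independent uniform elements $\rho_{u,v}\in\F$ for all $u,v\in V$. Let $\mA(G)_{u,v}=\rho_{u,v}$ if $u=v$ or $uv\in E$, and $\mA(G)_{u,v}=0$ otherwise. We say that a matrix $\mA$ \emph{encodes} $G$ if
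\[
(\mA^\ell)_{u,v}\ne0\iff\delta(u,v)\le\ell
\qquad\text{for all }u,v\in V\text{ and }0\le\ell\le6n.
\]
The next lemma is a variant of \cite[Theorem~7.1]{KS23}.

\begin{lemma}\label{lem:encode}
With probability $1-O(n^4/p)$, the matrix $\mA=\mA(G)$ encodes $G$ and the all-ones vector is cyclic for $\mA$.
\end{lemma}

\begin{proof}
Regard the $\rho_{u,v}$ as variables. If $\delta(u,v)>\ell$, then $(\mA^\ell)_{u,v}$ is identically zero. Otherwise, consider the walk that loops $\ell-\delta(u,v)$ times at $u$ and then follows a fixed shortest path to $v$. No other walk from $u$ uses the same multiset of edges, so its monomial has coefficient $1$ in $(\mA^\ell)_{u,v}$. This gives $O(n^3)$ nonzero polynomials of degree $O(n)$.

The determinant of $[\mathbf 1\,|\,\mA\mathbf 1\,|\cdots|\,\mA^{n-1}\mathbf 1]$ has degree at most $n^2$. It is nonzero, because it becomes a Vandermonde determinant when the off-diagonal variables are set to zero. Now apply the Schwartz--Zippel lemma \cite{Sch80,Zip79} and a union bound.
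\end{proof}

The \emph{truncated inverse} of $\mA$ is $\mM=(\mI-x\mA)^{-1}=\sum_{\ell=0}^hx^\ell\mA^\ell\in\cR^{n\times n}$. If $\mA$ encodes $G$ and $h\le6n$, then
\begin{equation}\label{eq:monotone}
[x^\ell]\mM_{u,v}\ne0\iff\delta(u,v)\le\ell\qquad\text{for all integers }\ell\le h.
\end{equation}

\paragraph{Hitting Sets}
Call $H\subseteq V$ \emph{$g$-good} for $G$ if, whenever $0<\delta(s,v)<\infty$, there is $u\in H\cup\{s\}$ with $1\le\delta(u,v)\le g$ and $\delta(s,v)=\delta(s,u)+\delta(u,v)$.

\begin{lemma}[\cite{UY91}]\label{lem:hit}
The set obtained by drawing $\lceil c(n/g)\ln n\rceil$ independent uniform vertices is $g$-good with probability at least $1-n^{2-c}$.
\end{lemma}

\begin{proof}
If $\delta(s,v)\le g$, take $u=s$. Otherwise, the $g$ vertices preceding $v$ on a fixed shortest path are all missed with probability at most $n^{-c}$.
\end{proof}

\section{Technical Overview}

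We ignore logarithmic factors in this section. The hitting set $H$ has $m$ vertices, and the degree bound is $h\approx n/m$.

\subsection{Why a Larger Hitting Set Helps}

To process an update at a vertex $z$, we need the row $\mM_{z,H}$ and the column $\mM_{H,z}$. Since $z$ is not known in advance, we store the blocks $\mM_{V,H}$ and $\mM_{H,V}$ as they were at a recent time. These have $nmh\approx n^2$ coefficients. Bringing them up to date after $k$ updates takes $h$ products of dimensions $n\times k\times m$, so it costs
\[
\MM(n,m,k)\cdot n/m.
\]
For $m=k$ this is the reset cost of \cite{BKP26}, and it decreases as $m$ grows. Between two resets, the current submatrix on $H$ has the form
\[
\mM_{H,H}=\mB+\mL\mQ,
\]
where $\mB$ is the old submatrix and $\mL,\mQ^\top$ have $O(k)$ columns. The factors $\mL,\mQ$ have $mkh\approx nk$ coefficients, and we can afford to maintain them. We cannot afford to multiply them out, or even to read $\mB$, since $\mB$ has $nm$ coefficients.

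\subsection{Searching Without Expanding (Section~\ref{sec:search})}

Suppose we know the distances $d_u$ from the source to the vertices $u$ of a set $S$, and want $\min_{u\in S}(d_u+\delta(u,v))$ for some vertex $v$. By \eqref{eq:monotone}, the minimum is at most $\ell$ exactly when, for random $\alpha_u$,
\[
[x^\ell]\sum_{u\in S}\alpha_ux^{d_u}\mM_{u,v}\ne0.
\]
So binary search reduces the task to computing a few single coefficients of this sum. The multipliers $\alpha_ux^{d_u}$ are monomials, so each entry $\mB_{u,v}$ contributes just one of its coefficients. For the correction, we first add up the rows $\alpha_ux^{d_u}\mL_{u,*}$, once for all $v$. One inner product of length $kh$ then remains. The cost per target is $|S|+kh$, rather than $|S|h$.

Dijkstra's algorithm needs many such steps with different sets $S$, and we cannot pay $kh$ per target in each of them. Two devices limit this cost. First, pieces of length about $2^j$ are relaxed together for all sources whose distances lie in a window of length $2^j$. An unsettled vertex that is reached in such a step will be settled within two more windows, so it is reached at most twice for each $j$. Second, we find the reached vertices without trying the others, by testing random combinations of targets along a binary tree. In total we spend constant time per pair and $kh$ time per vertex, which is $m^2+nk$.

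These devices have familiar relatives. Dyadic scheduling is used in online multiplication \cite{FS74}, testing by random combinations goes back to Freivalds \cite{Fre79}, and searches in geometric graphs commonly rely on a structure that reports unvisited neighbors \cite{EIK01}.

\subsection{Maintaining the Representation (Sections~\ref{sec:algebra} and~\ref{sec:dynamic})}

The updates also require entries $\mM_{u,v}$ with neither index in $H$. The whole matrix $\mM$ has $n^2h$ coefficients, which is too many to store. Following \cite{KS23}, we use a Frobenius form to express $\mM$ through the product of an $n\times m$ and an $m\times n$ polynomial matrix of degree $O(h)$. Any entry then costs $mh\approx n$ time. Each update adds $1$ to the inner dimension of this product, so the Frobenius form has to be renewed only once every $m$ updates. Combined with the usual lazy application of the Woodbury identity \cite{San04,BNS19}, this gives Theorem~\ref{thm:main}.

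\section{Dijkstra's Algorithm on an Implicit Matrix}\label{sec:search}

This section proves the search theorem behind all our results. It concerns a single graph $G$.

\begin{theorem}[Implicit search]\label{thm:search}
Let $g\le2n$ be a power of two and $h=3g$. Suppose that $\mA$ encodes $G$, that $\mM$ is its truncated inverse, and that $H$ is $g$-good for $G$. Let $s\in V$ and $H\cup\{s\}\subseteq T\subseteq D\subseteq V$. Suppose that, for some $r\ge1$,
\[
\mM_{T,D}=\mB+\mL\mQ,\qquad \mB\in\cR^{T\times D},\quad\mL\in\cR^{T\times r},\quad\mQ\in\cR^{r\times D},
\]
and that each coefficient of each entry of $\mB,\mL,\mQ$ can be read in constant time. Then we can compute $\delta(s,v)$ for all $v\in D$ in
\[
\tO\big(n+|D|\,(|T|+rh)\big)
\]
time, with error probability $\tO(n)/p$.
\end{theorem}

At the start of the search we draw independent uniform elements $\alpha_u\in\F$ for $u\in T$ and $\beta_v\in\F$ for $v\in D$. The search keeps a set $W\subseteq D$ of \emph{unsettled} vertices, initially $W=D$. The distance from $s$ to every settled vertex will be known.

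\subsection{Relaxing a Set of Sources}

For a nonempty set $S\subseteq T$ of settled vertices and for $v\in D$, let
\[
\lambda_S(v)=\min_{u\in S}\big(\delta(s,u)+\delta(u,v)\big).
\]
Our basic operation is $\Relax(S,\ell)$. It requires that
\begin{equation}\label{eq:window}
\ell-h\le\delta(s,u)\le\ell\qquad\text{for all }u\in S,
\end{equation}
and it reports every $v\in W$ with $\lambda_S(v)\le\ell$, together with the value $\lambda_S(v)$.

We implement it by \emph{tests}. For $Y\subseteq D$ and $\ell-h\le\ell'\le\ell$, define
\[
\Phi(Y,\ell')=\sum_{u\in S}\sum_{v\in Y}\alpha_u\beta_v\,[x^{\ell'-\delta(s,u)}]\mM_{u,v}.
\]
By \eqref{eq:window}, all exponents here are at most $h$. By \eqref{eq:monotone}, the coefficient of $\alpha_u\beta_v$ is nonzero exactly when $\delta(s,u)+\delta(u,v)\le\ell'$. Call the test \emph{faithful} if
\[
\Phi(Y,\ell')\ne0\iff\lambda_S(v)\le\ell'\text{ for some }v\in Y.
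\]
For fixed $S,Y,\ell'$, the expression $\Phi(Y,\ell')$ is a polynomial of degree at most two in $\alpha,\beta$. Hence the test is faithful with probability at least $1-2/p$.

\begin{lemma}\label{lem:relax}
After $O(|D|rh)$ initialization time, we can remove a vertex from $W$ in $\tO(rh)$ time, and we can perform $\Relax(S,\ell)$ in
\[
\tO\big(|S|(|D|+rh)+Nrh\big)
\]
time, where $N$ is the number of vertices reported. The operation makes $\tO(1+N)$ tests. These bounds and the correctness of the output hold provided that the tests are faithful.
\end{lemma}

\begin{proof}
For $Y\subseteq D$, let $q_Y=\sum_{v\in Y}\beta_v\mQ_{*,v}\in\cR^r$. Build a balanced binary tree with leaf set $D$, and let $D_z$ be the set of leaves below a node $z$. At $z$ we store $q_{D_z\cap W}$. These vectors are initialized bottom-up in $O(|D|rh)$ time. Removing a vertex from $W$ changes $O(\log n)$ of them, at a cost of $O(rh)$ each.

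Consider a call $\Relax(S,\ell)$, and put $\ell_0=\ell-h$. We first compute the row vector
\[
f=\sum_{u\in S}\alpha_u\,x^{\delta(s,u)-\ell_0}\,\mL_{u,*}\in\cR^{1\times r}
\]
in $O(|S|rh)$ time. The exponents are nonnegative by \eqref{eq:window}. For every $F\in\cR$ and $\ell_0\le\ell'\le\ell$ we have
$[x^{\ell'-\ell_0}]\big(x^{\delta(s,u)-\ell_0}F\big)=[x^{\ell'-\delta(s,u)}]F$,
because $\ell'-\ell_0\le h$. Substituting $\mM_{T,D}=\mB+\mL\mQ$ into the definition of $\Phi$ therefore gives
\begin{equation}\label{eq:test}
\Phi(Y,\ell')=\sum_{u\in S}\sum_{v\in Y}\alpha_u\beta_v\,[x^{\ell'-\delta(s,u)}]\mB_{u,v}\;+\;[x^{\ell'-\ell_0}]\,(f\,q_Y).
\end{equation}
The double sum reads at most one coefficient of each $\mB_{u,v}$. The last term is one coefficient of a sum of $r$ polynomial products. So for $Y=D_z\cap W$, we can evaluate \eqref{eq:test} in $O(|S||D_z|+rh)$ time.

Starting at the root, we test $\Phi(D_z\cap W,\ell)$ and continue to the children of $z$ only if the result is nonzero. The leaves with a nonzero result are exactly the $N$ vertices to be reported, and we visit $O(1+N\log n)$ nodes. The sets $D_z$ on one level are disjoint, so this traversal takes $\tO(|S||D|+(1+N)rh)$ time.

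For a reported vertex $v$ we have $\ell_0\le\lambda_S(v)\le\ell$. We find $\lambda_S(v)$ by binary search with the tests $\Phi(\{v\},\ell')$, in $\tO(|S|+rh)$ time. Since $N\le|D|$ and $|S|\ge1$, the total is as claimed.
\end{proof}

\subsection{Scheduling the Relaxations}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
We keep a label $d_v$ for every $v\in D$. Initially $d_s=0$ and all other labels are $\infty$. For $\tau=0,1,\dots,n-1$, round $\tau$ consists of two steps.
\begin{enumerate}
\item Settle every $v\in W$ with $d_v=\tau$, that is, remove it from $W$.
\item For each $j\in\{0,\dots,\log_2g\}$ such that $2^j$ divides $\tau+1$, let
\[
S=\{u\in T\setminus W:\ \tau-2^j<d_u\le\tau\}.
\]
If $S\ne\emptyset$, call $\Relax(S,\tau+2^{j+1})$, and set $d_v\gets\min\{d_v,\lambda_S(v)\}$ for every reported vertex $v$. We call $j$ the \emph{scale} of this call.
\end{enumerate}
At the end we return the labels. Assume for now that all tests are faithful.

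\paragraph{Correctness}
We prove by induction on $\tau$ that, after step 1 of round $\tau$, the settled vertices are exactly those $v\in D$ with $\delta(s,v)\le\tau$, and that they satisfy $d_v=\delta(s,v)$. This is clear for $\tau=0$.

Whenever the claim holds in a round, the calls of that round satisfy \eqref{eq:window}, since $3\cdot2^j\le h$. They also preserve the inequality $d_v\ge\delta(s,v)$, since $\lambda_S(v)\ge\delta(s,v)$. So no vertex is settled too early, and it remains to show that a vertex $v\in D$ with $\delta(s,v)=\tau\ge1$ has label $\tau$ when round $\tau$ begins.

As $H$ is $g$-good, there is $u\in T$ with $\tau=\delta(s,u)+w$, where $w=\delta(u,v)\in[1,g]$. Let $j$ satisfy $2^j\le w<2^{j+1}$. Let $\tau'$ be the least integer such that $\tau'\ge\delta(s,u)$ and $2^j$ divides $\tau'+1$. Then
\[
\tau'<\delta(s,u)+2^j\le\tau\qquad\text{and}\qquad\tau=\delta(s,u)+w<\tau'+2^{j+1}.
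\]
By induction, in step 2 of round $\tau'$ the vertex $u$ belongs to the set $S$ of scale $j$, and $v$ is unsettled. That call reports $v$ with $\lambda_S(v)=\tau$, which completes the induction. A vertex that is unreachable from $s$ is never reported and keeps the label $\infty$.

\paragraph{Time Complexity}
At each scale, a vertex of $T$ belongs to $S$ in at most one call. So the sizes $|S|$ sum to $\tO(|T|)$.

If $v$ is reported at scale $j$ in round $\tau$, then $v$ is unsettled and $\lambda_S(v)\le\tau+2^{j+1}$. Hence
\[
\tau<\delta(s,v)\le\tau+2^{j+1}.
\]
At most two values of $\tau$ satisfy this and have $\tau+1$ divisible by $2^j$. So the numbers $N$ of reported vertices sum to $\tO(|D|)$.

By Lemma~\ref{lem:relax}, all calls and all removals from $W$ take $\tO(|T|(|D|+rh)+|D|rh)$ time. If we keep the vertices in buckets by label, the remaining work is $\tO(n)$. Since $|T|\le|D|$, the stated bound follows.

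\paragraph{Error Probability}
Consider an ideal execution in which each test receives the answer that a faithful test would give. It makes $\tO(n)$ tests, and these do not depend on $\alpha$ and $\beta$. With probability $1-\tO(n)/p$ they are all faithful, and then the real execution coincides with the ideal one. To make the time bound unconditional, we abort any execution that exceeds it.
\end{proof}

\section{Updating the Truncated Inverse}\label{sec:algebra}

We now develop the algebraic operations that will supply the matrices $\mB,\mL,\mQ$. Throughout this section, $h=O(n)$.

\subsection{Factorizations}

\begin{definition}
A \emph{factorization of width $w$} of $\mM\in\cR^{n\times n}$ is a pair of matrices $\mX\in\F[x]^{n\times w}$ and $\mY\in\F[x]^{w\times n}$, with entries of degree at most $2h$, such that
\[
[x^\ell]\mM=[x^{h+\ell}](\mX\mY)\qquad\text{for }0\le\ell\le h.
\]
\end{definition}

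\begin{lemma}\label{lem:factor}
Let $(\mX,\mY)$ be a factorization of $\mM$ of width $w$.
\begin{enumerate}
\item[(a)] Any $a\times b$ submatrix of $\mM$ can be computed in $\tO(h\cdot\MM(a,w,b))$ time. A single entry can be computed in $\tO(hw)$ time.
\item[(b)] Let $\mL\in\cR^{n\times r}$ and $\mQ\in\cR^{r\times n}$, with entries regarded as polynomials of degree at most $h$. Appending the columns of $x^h\mL$ to $\mX$ and the rows of $\mQ$ to $\mY$ gives a factorization of $\mM+\mL\mQ$ of width $w+r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), multiply the corresponding rows of $\mX$ by the corresponding columns of $\mY$. For (b), the new product is $\mX\mY+x^h\mL\mQ$.
\end{proof}

A Frobenius form yields a narrow factorization. This is the idea that Karczmarz and Sankowski \cite{KS23} use to compute submatrices of the first $h$ powers of a matrix, and we include a proof in our notation.

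\begin{lemma}\label{lem:frobfactor}
Given a Frobenius form of $\mA$, we can compute a factorization of width $\lceil n/h\rceil$ of its truncated inverse in $\tO(n^2)$ time.
\end{lemma}

\begin{proof}
Let $v$ be the first column of $\mK$, and let $y_i=\mA^iv$ for $i\ge0$. The columns of $\mK$ are $y_0,\dots,y_{n-1}$. If $c$ is the last column of $\mC$, then $y_{i+n}=\sum_{j=1}^nc[j]\,y_{i+j-1}$ for all $i\ge0$. Each coordinate of the sequence $(y_i)$ thus satisfies a known linear recurrence of order $n$, and its first $n+2h=O(n)$ terms can be found by one power series division. This takes $\tO(n^2)$ time over all coordinates.

Let $z_0^\top,\dots,z_{n-1}^\top$ be the rows of $\mK^{-1}$, and put $z_i=0$ for $i\ge n$. Then
\[
\mA^\ell=(\mA^\ell\mK)\,\mK^{-1}=\sum_{i\ge0}y_{i+\ell}\,z_i^\top.
\]
For $0\le j<\lceil n/h\rceil$, let column $j$ of $\mX$ and row $j$ of $\mY$ be
\[
\sum_{a=0}^{2h-1}y_{jh+a}\,x^a\qquad\text{and}\qquad\sum_{b=0}^{h-1}z_{jh+b}^\top\,x^{h-b},
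\]
respectively. For $0\le\ell\le h$, the terms of degree $h+\ell$ in their product are those with $a=b+\ell$, and this value of $a$ is at most $2h-1$. Therefore
\[
[x^{h+\ell}](\mX\mY)=\sum_j\sum_{b=0}^{h-1}y_{jh+b+\ell}\,z_{jh+b}^\top=\mA^\ell.\qedhere
\]
\end{proof}

\subsection{Batch Updates}

Write a batch of $k$ entry updates as $\mA'=\mA+\mU\mV^\top$, where $\mU,\mV\in\F^{n\times k}$ have at most one nonzero entry per column. The Woodbury identity relates the truncated inverses by
\begin{equation}\label{eq:woodbury}
\mM'=\mM+\underbrace{\mM\mU\mN}_{\mL}\;\underbrace{\mV^\top\mM}_{\mQ},
\qquad\text{where }\ \mN=x(\mI-\mZ)^{-1}\ \text{ and }\ \mZ=x\mV^\top\mM\mU.
\end{equation}
Up to scalar factors, $\mM\mU$ consists of $k$ columns of $\mM$, and $\mV^\top\mM$ consists of $k$ rows. Since $\mZ^{h+1}=0$, we have $(\mI-\mZ)^{-1}=\prod_{0\le i\le\log_2h}(\mI+\mZ^{2^i})$. So $\mN$ can be computed from $\mZ$ in $\tO(h\cdot\MM(k,k,k))$ time.

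\begin{definition}
Fix a parameter $m$ and a set $H\subseteq V$ of size $\tO(m)$. A \emph{snapshot} of $\mM$ consists of a factorization of $\mM$ of width at most $3m$, together with the explicit blocks $\mM_{V,H}$ and $\mM_{H,V}$.
\end{definition}

\begin{lemma}\label{lem:batch}
Given a snapshot of $\mM$ and a batch of $k\le m$ entry updates, we can compute the matrices $\mL,\mQ$ of \eqref{eq:woodbury} and the blocks $\mM'_{V,H}$ and $\mM'_{H,V}$ in $\tO(h\cdot\MM(n,m,k))$ time.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:factor}(a) gives $\mM\mU$ and $\mQ=\mV^\top\mM$ within this time, and $\mZ$ can be read off from $\mM\mU$. Computing $\mN$ and $\mL$ takes $\tO(h\cdot\MM(n,k,k))$ time. Finally, $\mM'_{V,H}=\mM_{V,H}+\mL\mQ_{*,H}$ and $\mM'_{H,V}=\mM_{H,V}+\mL_{H,*}\mQ$. Each of these is one product with dimensions $n$, $k$ and $\tO(m)$.
\end{proof}

\section{Dynamic Algorithms}\label{sec:dynamic}

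We first maintain the representation required by Theorem~\ref{thm:search}, and then derive the graph results.

\subsection{Maintaining a Submatrix Implicitly}

\begin{theorem}\label{thm:algebraic}
Let $k\le m\le n$ be powers of two, let $n/m\le h=O(n/m)$, and fix $H\subseteq V$ of size $\tO(m)$. Suppose that $\mA\in\F^{n\times n}$ undergoes $\poly(n)$ entry updates and is always generic, and that a cyclic vector of the initial matrix is given. There is a data structure, correct with high probability, with initialization time $\tO(n^\omega)$, storage $\tO(n^2)$ and worst-case update time
\[
\tO\Big(nk+\MM(n,m,k)\cdot\frac n{mk}\Big)
\]
that supports the following query. Given $s,t\in V$, let $T=H\cup\{s,t\}$. In $\tO(nk)$ time, the query provides constant-time access to the coefficients of matrices $\mB,\mL,\mQ$ such that $\mM_{T,T}=\mB+\mL\mQ$, where $\mM$ is the current truncated inverse and $\mL$ has $O(k)$ columns.
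\end{theorem}

\begin{proof}
Let $\mA^{(i)}$ and $\mM^{(i)}$ be the matrices after $i$ updates. Two background processes produce slightly outdated snapshots. A foreground process accounts for the updates made since the latest one. In each update, the background work is done first.

\paragraph{Initialization}
We compute a Frobenius form of $\mA^{(0)}$, and from it a factorization of $\mM^{(0)}$ of width $\lceil n/h\rceil\le m$ by Lemma~\ref{lem:frobfactor}. The two blocks of the first snapshot take $\tO(h\cdot\MM(n,m,m))\le\tO(n^\omega)$ time by Lemma~\ref{lem:factor}(a).

\paragraph{Renewing the Frobenius Form}
For $a=1,2,\dots$, we do the following work evenly over the updates $am+1,\dots,(a+1)m$. We turn the Frobenius form of $\mA^{((a-1)m)}$ into one of $\mA^{(am)}$ by Theorem~\ref{thm:frobupdate}. We then compute a factorization of $\mM^{(am)}$ of width at most $m$ by Lemma~\ref{lem:frobfactor}. The cost per update is
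\[
\tO\Big(\MM(n,m,m)\cdot\frac n{m^2}\Big)\le\tO\Big(\MM(n,m,k)\cdot\frac n{mk}\Big).
\]

\paragraph{Renewing the Snapshot}
For $b=1,2,\dots$, we build a snapshot of $\mM^{(bk)}$, spreading the work evenly over the updates $bk+1,\dots,(b+1)k$. The snapshot of $\mM^{((b-1)k)}$ is complete when this work starts. We apply Lemma~\ref{lem:batch} to it. This gives the two blocks of $\mM^{(bk)}$, and matrices $\mL_b,\mQ_b$ with
\[
\mM^{(bk)}=\mM^{((b-1)k)}+\mL_b\mQ_b.
\]
For the factorization, let $a=\max\{0,\lfloor bk/m\rfloor-1\}$. The first process has finished its factorization of $\mM^{(am)}$ by the end of update $bk$. Using Lemma~\ref{lem:factor}(b), we append to a copy of it all pairs $\mL_{b'},\mQ_{b'}$ with $am<b'k\le bk$. As $k$ divides $m$, the result is a factorization of $\mM^{(bk)}$. As $bk-am<2m$, its width is at most $3m$.

Each snapshot is written to new memory, so the previous one stays usable. The copying takes $\tO(nmh)$ time, which is within the bound of Lemma~\ref{lem:batch}. The cost per update is thus $\tO(h\cdot\MM(n,m,k)/k)$, as required.

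Consequently, after the background work of update $i$, we have a snapshot of $\mM^{(\sigma(i))}$, where
\[
\sigma(i)=\max\{0,(\lfloor i/k\rfloor-1)k\}.
\]
The function $\sigma$ is nondecreasing, and $0<i-\sigma(i)<2k$ for $i\ge1$. Any entry of $\mM^{(\sigma(i))}$ can be computed in $\tO(mh)=\tO(n)$ time. Entries with an index in $H$ are stored explicitly.

\paragraph{Recent Updates}
Suppose that update $i$ adds $c_i$ to entry $(u_i,v_i)$. The case $k=1$ of \eqref{eq:woodbury} gives $\mM^{(i)}=\mM^{(i-1)}+\phi_i\psi_i^\top$, where
\[
\phi_i=\mM^{(i-1)}e_{u_i},\qquad
\psi_i^\top=\gamma_i\,e_{v_i}^\top\mM^{(i-1)},\qquad
\gamma_i=\frac{xc_i}{1-xc_i\,\phi_i[v_i]}.
\]
These vectors do not depend on which snapshot is in use. For any $\sigma<i$ we have $\mM^{(i-1)}=\mM^{(\sigma)}+\sum_{\sigma<j<i}\phi_j\psi_j^\top$. So for every $z\in V$,
\begin{align}
\phi_i[z]&=\mM^{(\sigma)}_{z,u_i}+\sum_{\sigma<j<i}\phi_j[z]\,\psi_j[u_i],\label{eq:phi}\\
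\psi_i[z]&=\gamma_i\Big(\mM^{(\sigma)}_{v_i,z}+\sum_{\sigma<j<i}\phi_j[v_i]\,\psi_j[z]\Big).\label{eq:psi}
\end{align}
We never compute the vectors in full. The \emph{record} of update $i$ contains
\begin{itemize}
\item the element $\gamma_i$,
\item the entries $\psi_j[u_i]$ and $\phi_j[v_i]$ for $\sigma(i)<j<i$, and
\item the entries $\phi_i[z]$ and $\psi_i[z]$ for $z\in H$.
\end{itemize}

The records give access to any other coordinate. Let $\sigma=\sigma(i)$, and suppose that the records of updates $\sigma+1,\dots,i'$ are available, where $i'\le i$. To \emph{expand} a vertex $z$ means to compute $\phi_j[z]$ and $\psi_j[z]$ for all $\sigma<j\le i'$. We do so by evaluating \eqref{eq:phi} and \eqref{eq:psi} in increasing order of the update index. Since $\sigma(j)\le\sigma$ for every $j\le i$, all the multipliers needed are in the records. The evaluation uses $O(k)$ entries of $\mM^{(\sigma)}$ and $O(k^2)$ operations in $\cR$. It takes $\tO(nk+k^2h)=\tO(nk)$ time, because $kh\le mh=O(n)$.

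\paragraph{Update}
To create the record of update $i$, let $\sigma=\sigma(i)$ and expand $u_i$ and $v_i$ with $i'=i-1$. This gives the second item of the record. One more use of \eqref{eq:phi} gives $\phi_i[v_i]$, and hence $\gamma_i$. For $z\in H$, we evaluate \eqref{eq:phi} and \eqref{eq:psi} from the explicit blocks of the snapshot and the earlier records. This takes $\tO(|H|kh)=\tO(nk)$ time.

\paragraph{Query}
After $i$ updates, let $\sigma=\sigma(i)$ and $\mB=\mM^{(\sigma)}_{T,T}$. At most four entries of $\mB$ lie outside the explicit blocks, and we compute these in $\tO(n)$ time. The other entries are accessed in place. For $\sigma<j\le i$, let the columns of $\mL$ be the vectors $\phi_j$ restricted to $T$, and let the rows of $\mQ$ be the vectors $\psi_j^\top$ restricted to $T$. (If $i=0$, use a single zero column and row.) Their coordinates in $H$ are in the records, and we obtain the other two by expanding $s$ and $t$ with $i'=i$. Then $\mM^{(i)}_{T,T}=\mB+\mL\mQ$, and the time is $\tO(nk)$.

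\paragraph{Space}
At any time we need $O(1)$ Frobenius forms, factorizations and snapshots, each of size $\tO(n^2)$. We also need the last $O(m/k)$ pairs $\mL_b,\mQ_b$, each of size $O(nkh)$, and the last $2k$ records, each of size $\tO(n)$. The total is $\tO(n^2)$.
\end{proof}

\subsection{Dynamic and Sensitivity Distances}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Round $k$ and $m$ down to powers of two. Let $g$ be the least power of two with $g\ge n/m$, and let $h=3g$. Sample the elements $\rho_{u,v}$ and the set $H$ of Lemma~\ref{lem:hit} once, at initialization. Then $|H|=O(m\log n)$.

An edge update changes one entry of $\mA(G)$, and we pass this change to the data structure of Theorem~\ref{thm:algebraic}. To answer a query, we obtain $\mB,\mL,\mQ$ from that data structure and apply Theorem~\ref{thm:search} with $D=T=H\cup\{s,t\}$ and $r=O(k)$. The time is
\[
\tO\big(nk+n+m(m+kh)\big)=\tO(nk+m^2).
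\]

\paragraph{Error Probability}
Fix any random choices of the adversary, and consider the $\poly(n)$ operations that it issues when all answers are correct. Distances are determined by the graph, so this sequence is independent of our random choices. Take $p$ and the constant $c$ of Lemma~\ref{lem:hit} large enough. By Lemmas~\ref{lem:encode} and~\ref{lem:hit} and a union bound, the following holds with high probability for every graph $G$ in the sequence: $\mA(G)$ encodes $G$, the all-ones vector is cyclic for it, and $H$ is $g$-good. Also with high probability, all applications of Theorems~\ref{thm:frobupdate} and~\ref{thm:search} succeed. In that event every answer is correct, and the adversary does issue this sequence.

\paragraph{Choice of Parameters}
Let $k=n^\kappa$ and $m=n^\mu$ with $\mu=(1+\kappa)/2$. The query exponent is $1+\kappa$. The update exponent is the maximum of $1+\kappa$ and
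\[
\eta(\kappa)=\omega(1,\mu,\kappa)+1-\mu-\kappa.
\]
For $\kappa=0.5059$ and $\mu=0.75295$, Theorem~\ref{thm:rect} gives
\[
\omega(1,\mu,\kappa)\le1.129425+\tfrac14\,(1.48834+0.67190+0.38092)<1.76472.
\]
Hence $\eta(\kappa)<1.5059$, and both operations take $O(n^{1.506})$ time.
\end{proof}

For these parameters, Theorem~\ref{thm:frobupdate} is not essential. Computing each Frobenius form from scratch instead adds $\tO(n^\omega/m)=O(n^{1.498})$ time per update.

The other numbers in Section~\ref{sec:results} follow in the same way. At $\kappa=1/2$ we have $\omega(1,\frac34,\frac12)\le169/96$, so $\eta(1/2)<1.511$. The condition $\kappa(1+\mu)\le\mu$ holds exactly when $\kappa\le\sqrt2-1$, and then $\eta(\kappa)=2-\kappa$. The reset exponent of \cite{BKP26} is $\omega(1,\kappa,\kappa)+1-2\kappa$, which Theorem~\ref{thm:rect} bounds by $2-\kappa+\kappa^2/4$. This bound equals $1.5625$ at $\kappa=1/2$, and it meets $1+\kappa$ at the value $5-2\sqrt3\approx1.536$. Finally, convexity of $\omega(\cdot,\cdot,\cdot)$ \cite{LR83} gives
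\[
\eta(\kappa)\le\tfrac12\big(\omega(1,\kappa,\kappa)+1-2\kappa\big)+\tfrac12\big(\omega(1,1,\kappa)-\kappa\big).
\]
So, whatever the true exponents are, we close at least half of the gap between the reset exponent of \cite{BKP26} and that of an ordinary dynamic matrix inverse \cite{San04}. For $\kappa\le1/2$ this yields $\eta(\kappa)\le2-\kappa+\kappa^2/8$, which is the improvement claimed along the whole tradeoff.

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
Let $k,g\le n$ be powers of two and $h=3g$, and sample $\rho$ and $H$ as before. Here we store the whole truncated inverse, as in \cite{San05}, so Frobenius forms are not needed. The initial matrix $\mM^{(0)}$ is computed in $\tO(hn^\omega)$ time. During the updates $bk+1,\dots,(b+1)k$, we compute all of $\mM^{(bk)}$ from $\mM^{((b-1)k)}$ by \eqref{eq:woodbury}. This costs $\tO(h\cdot\MM(n,n,k)/k)$ per update. At update $i$, we compute the full vectors $\phi_i$ and $\psi_i$ from \eqref{eq:phi} and \eqref{eq:psi} with $\sigma=\sigma(i)$, in $\tO(nkh)$ time.

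We thus have explicit access to all terms of
\[
\mM^{(i)}=\mM^{(\sigma(i))}+\sum_{\sigma(i)<j\le i}\phi_j\psi_j^\top.
\]
A query applies Theorem~\ref{thm:search} with $T=H\cup\{s\}$, $D=V$ and $r\le2k$. It takes $\tO(n^2/g+nkg)$ time. Choose $k=\Theta(n^{1/2})$ and $g=\Theta(n^{1/4})$. Since $\omega(1,1,\frac12)=2$, updates and queries take $O(n^{7/4+\epsilon})$ time.

To report a shortest path to a reachable vertex $t$, group the vertices into layers by their distance from $s$. Starting at $t$, repeatedly move to the smallest-numbered in-neighbor in the preceding layer. Each layer is scanned at most once, with an adjacency matrix used to check edges, so this takes $O(n)$ time. The path is determined by the graph, so the error analysis of Theorem~\ref{thm:main} applies unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sens}]
For every power of two $m\le n$, choose $g$, $h$ and $H$ as in the proof of Theorem~\ref{thm:main}, and compute a snapshot of the truncated inverse $\mM$ of $\mA(G)$. This takes $\tO(n^\omega)$ time and $\tO(n^2)$ words in total.

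Given a batch of $k$ changes, use the snapshot with the largest $m\le\sqrt{nk}$. Note that $k\le2m$. The matrix $\mZ$ in \eqref{eq:woodbury} is obtained from a $k\times k$ submatrix of $\mM$, which Lemma~\ref{lem:factor}(a) provides. We compute $\mZ$, then $\mN$, and then $\mL_{H,*}=(\mM\mU)_{H,*}\,\mN$. The matrices $(\mM\mU)_{H,*}$ and $\mQ_{*,H}$ are read from the explicit blocks. Altogether this takes $\tO(h\cdot\MM(m,k,k))$ time, which is the claimed bound because $h=O(\sqrt{n/k})$.

For a query $(s,t)$, let $T=H\cup\{s,t\}$. The missing rows of $\mL$, columns of $\mQ$ and entries of $\mB=\mM_{T,T}$ require $O(k)$ entries of $\mM$ and two vector--matrix products with $\mN$. This takes $\tO(nk+k^2h)=\tO(nk)$ time. With high probability, the modified matrix encodes the modified graph and $H$ is $g$-good for that graph. Theorem~\ref{thm:search} with $D=T$ then returns the distance in $\tO(m^2+nk)=\tO(nk)$ time.
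\end{proof}

\end{document}
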